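\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\la{\langle}
\def\ra{\rangle}
\def\bbR{{\mathbb R}}
\def\bbE{{\mathbb E}}
\def\bbP{{\mathbb P}}
\def\bG{{\boldsymbol G}}
\def\be{{\boldsymbol e}}
\def\bh{{\boldsymbol h}}
\def\bu{{\boldsymbol u}}
\def\bv{{\boldsymbol v}}
\def\bx{{\boldsymbol x}}
\def\by{{\boldsymbol y}}
\def\bsig{{\boldsymbol\sigma}}
\def\btau{{\boldsymbol\tau}}
\def\bSig{{\boldsymbol\Sigma}}
\def\cE{{\mathcal E}}
\def\cP{{\mathcal P}}
\def\cZ{{\mathcal Z}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\def\de{{\mathrm d}}
\def\tmix{{t_{\mathsf{mix}}}}

\title{Exponentially Slow Mixing of the SK Model\\ Throughout the Spin Glass Phase}
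\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Glauber dynamics for the zero-field Sherrington--Kirkpatrick model has exponentially large worst-case mixing time at every inverse temperature $\beta>1$. This range is optimal. An exponential bound was previously known for sufficiently large $\beta$, and a stretched exponential bound for all $\beta>1$. We also show that exponentially deep bottlenecks occur arbitrarily close to the equilibrium free energy: for each $\delta>0$, one of them has Gibbs mass at least $e^{-\delta N}$.
\end{abstract}

\maketitle

\section{Model and notions of traps}

Let $\bG$ be an $N\times N$ matrix with independent standard Gaussian entries. On $\bSig_N=\{\pm1\}^N$, the Sherrington--Kirkpatrick (SK) Hamiltonian \cite{SK75} and the overlap are
\begin{equation}\label{eq:H}
H(\bsig)=\la\bsig,\bG\bsig\ra/\sqrt{2N},\qquad R(\bsig,\btau)=\la\bsig,\btau\ra/N.
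\end{equation}
Thus $\bbE H(\bsig)H(\btau)=NR(\bsig,\btau)^2/2$. For $\beta>0$ and $A\subseteq\bSig_N$, set
\[
Z(A)=\sum_{\bsig\in A}e^{\beta H(\bsig)},\qquad
\mu_\beta(A)=\frac{Z(A)}{Z(\bSig_N)},\qquad
F(\beta)=\lim_{N\to\infty}\frac1N\bbE\log Z(\bSig_N).
\]
In this normalization the critical point is $\beta_c=1$, meaning that $F(\beta)=\log2+\beta^2/4$ exactly when $\beta\le1$. A step of Glauber dynamics resamples a uniformly chosen spin from its conditional law under $\mu_\beta$. We write $\tmix(\beta)$ for the number of steps needed to come within total variation distance $1/4$ of $\mu_\beta$ from the worst starting point.

Rapid mixing was proved for $\beta<1/4$ in \cite{EKZ22}, and later for $\beta$ up to and slightly beyond $1/2$ in \cite{Wan26,BLO26}. Recent preprints show that $\tmix(\beta)$ has order $N\log N$ for all $\beta<1$ \cite{OAI26a}, and that $\tmix(1)=N^{5/3+o(1)}$ \cite{OAI26b}.

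For $\beta>1$, physicists have proposed relaxation times of order $e^{N^{1/3+o(1)}}$ (see e.g.\ \cite{MG09}). Sellke \cite{Sel25} showed that the worst case is much slower at very low temperature: there are absolute constants $\beta_0,c>0$ such that $\tmix(\beta)\ge e^{c\beta N}$ with high probability for each $\beta>\beta_0$. (His Hamiltonian is $\sqrt2$ times ours, which only changes the constants.) His bottlenecks surround the gapped local maxima of \cite{MSS24,DGZ23}, and $\beta$ has to be large so that an energy barrier outweighs the entropy of a Hamming sphere. The best lower bound we know of that covers all $\beta>1$ is $e^{N^{1/10000}}$, from \cite{OAI26c}; it holds even from a typical Gibbs sample. Ben Arous and Jagannath \cite{BJ18} obtained exponential bounds for many mixed $p$-spin models from barriers in the overlap of two replicas, but their examples exclude the SK model.

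We prove that the threshold $\beta_0$ can be replaced by any number larger than $\beta_c$.

\begin{theorem}\label{thm:main}
For every $\beta_*>1$ there is $c>0$ such that for all $\beta\ge\beta_*$,
\[
\lim_{N\to\infty}\bbP[\tmix(\beta)\ge e^{c\beta N}]=1.
\]
\end{theorem}

Combined with \cite{OAI26a,OAI26b}, this shows that the worst-case mixing time is polynomial for $\beta\le1$ and exponential for $\beta>1$. There is no stretched exponential phase in between. Theorem~\ref{thm:main} comes from a statement about the Gibbs measure. For $\bx\in\bSig_N$ and $r\in[-1,1]$, consider the Hamming ball and its boundary sphere
\[
B_r(\bx)=\{\bsig:R(\bx,\bsig)\ge r\},\qquad
S_r(\bx)=\{\bsig:r\le R(\bx,\bsig)<r+2/N\}.
\]

\begin{definition}\label{def:trap}
A ball $B_r(\bx)$ with $r\in(0,1]$ is a \textbf{$(c,\delta)$-trap} if
\[
\mu_\beta(S_r(\bx))\le e^{-cN}\mu_\beta(B_r(\bx))
\qquad\text{and}\qquad
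\mu_\beta(B_r(\bx))\ge e^{-\delta N}.
\]
\end{definition}

\begin{theorem}\label{thm:traps}
For every $\beta>1$ and $\delta>0$ there is $c>0$ such that, for $N$ large, a $(c,\delta)$-trap exists with probability at least $1-e^{-cN}$.
\end{theorem}

Started from $\mu_\beta$ conditioned on a trap, the dynamics leaves it within $t$ steps with probability at most $te^{-cN}$. So for every $\delta>0$, the starting points from which mixing takes time $e^{\Omega_{\beta,\delta}(N)}$ have Gibbs mass at least $e^{-\delta N}/2$. This mass cannot be improved to a constant, since mixing from a typical Gibbs sample takes time $e^{o(N)}$ \cite{OAI26d}. Our argument is by contradiction and we do not obtain an explicit $c$. It also does not address uniformly random initialization or a nonzero external field.

The proof does not use gapped states. Instead it counts \emph{plateaus}: configurations $\bx$ for which $Z(B_r(\bx))$ is nearly constant, on the exponential scale, over a fixed range of $r$. This is a flatness condition on the Franz--Parisi potential \cite{FP95}. A weak rank-one spike turns a plateau into a trap, and we deduce that plateaus must be scarce if there are no traps. We then produce too many plateaus, by sampling $\bsig$ subject to a weak attraction towards a replica $\btau$ whose disorder is slightly perturbed.

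These two steps are the new part of the paper. They rely on two Guerra--Talagrand bounds, collected in Proposition~\ref{prop:replicas}. The first is a form of disorder chaos in the spirit of \cite{Che13}. The second says that certain violations of ultrametricity have an extensive cost, as predicted in \cite{FPV93}. It is a version of the three-replica locking estimate of \cite{OAI26c}. That paper also uses the alternative between a two-replica barrier and stationarity of the Parisi functional on an interval, which appears in our Lemma~\ref{lem:zeta}. We prove both bounds, in the form we need, in Section~\ref{sec:replicas}.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:traps}}\label{sec:main}

Fix $\beta>1$ and $\delta>0$, and write $F=F(\beta)$. Low temperature enters through the following fact.

\begin{proposition}[\cite{Ton02,Tal06b,Pan08}]\label{prop:derivative}
The function $F$ is differentiable, and $0\le F'(\beta)<\beta/2$ for $\beta>1$.
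\end{proposition}

Indeed $F'(\beta)=\frac\beta2(1-\int q^2\,\de\zeta(q))$ for the Parisi measure $\de\zeta$, which is not the point mass at $0$ when $\beta>1$. Define $0<a<b<1$ by
\begin{equation}\label{eq:ab}
F'(\beta)=\frac\beta2(1-8b^2),\qquad a=b^2/2.
\end{equation}

Let $H^\perp$ be an independent copy of $H$, and put $H_\phi=\cos(\phi)H+\sin(\phi)H^\perp$. For $w=\cos\phi$, define the constrained free energies
\begin{align*}
F^{(2)}_N(w,s)&=\frac1N\bbE\log\sum_{R(\btau,\bsig)=s}e^{\beta H_\phi(\btau)+\beta H(\bsig)},\\
F^{(3)}_N(s,s',r)&=\frac1N\bbE\log\sum_{\substack{R(\btau,\bsig)=s,\ R(\btau,\bsig')=s'\\ R(\bsig,\bsig')=r}}e^{\beta H(\btau)+\beta H(\bsig)+\beta H(\bsig')},
\end{align*}
with value $-\infty$ when the sum is empty. The next proposition is proved in Section~\ref{sec:replicas}.

\begin{proposition}\label{prop:replicas}
Suppose that for each $s\in(0,b)$ there are $s_N\to s$ with $\limsup_N F^{(2)}_N(1,s_N)\ge2F$. Then there exist $\rho\in(0,a/3)$ and $c_0\in(0,1)$ such that for all $N$,
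\begin{align}
F^{(2)}_N(w,s)&\le2F-c_0(1-w)
&&\text{if }\rho\le s\le3\rho\text{ and }1-c_0\le w\le1,\label{eq:chaos}\\
F^{(3)}_N(s,s',r)&\le3F-c_0(s-s')^2+\beta^2(r-a)^2
&&\text{if }|s'|\le s\le3\rho.\label{eq:locking}
\end{align}
\end{proposition}

We use some standard facts without further comment. For nonempty $A$, the quantity $\frac1N\log Z(A)$ is an $O(N^{-1/2})$-Lipschitz function of the disorder, and the same holds for sums over pairs or triples. By Gaussian concentration, any polynomial number of these quantities are simultaneously within $o(1)$ of their means with probability $1-o(1)$. Also $\max|H|\le N$ with probability $1-o(1)$, and $\bbE\max|H|\le N$ for large $N$. Finally $Z(-A)=Z(A)$.

The depth of the best trap is measured by
\[
T_N=\max_{\bx\in\bSig_N,\ r\in(0,1]}\min\left\{\frac1N\log\frac{Z(B_r(\bx))}{Z(S_r(\bx))},\ \delta+\frac1N\log\mu_\beta(B_r(\bx))\right\},
\]
which is again $O(N^{-1/2})$-Lipschitz in $\bG$. Our goal is to show that
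\begin{equation}\label{eq:goal}
\liminf_{N\to\infty}\bbE T_N>0.
\end{equation}
\emph{In Lemmas~\ref{lem:few}--\ref{lem:many} we assume that \eqref{eq:goal} fails}, and restrict $N$ to a subsequence along which $\limsup\bbE T_N\le0$. There is then a deterministic sequence $\omega_N\downarrow0$ such that $\bbP[\bG\in\Omega]\to1$, where $\Omega$ is the set of matrices for which $\max|H|\le N$, $|\frac1N\log Z(\bSig_N)-F|\le\omega_N$, and
\begin{equation}\label{eq:notrap}
Z(B_r(\bx))\le e^{\omega_NN}\max\big\{Z(S_r(\bx)),\,e^{(F-\delta)N}\big\}
\qquad\text{for all }\bx\in\bSig_N,\ r\in(0,1].
\end{equation}

\begin{definition}\label{def:plateau}
A point $\bx\in\bSig_N$ is an \textbf{$(\ell,\iota)$-plateau} if
\[
e^{(\ell-\iota)N}\le Z(B_b(\bx))\le Z(B_a(\bx))\le e^{(\ell+\iota)N}.
\]
The set of such points is denoted $P_{\ell,\iota}=P_{\ell,\iota}(\bG)$.
\end{definition}

The first lemma says that, in the absence of traps, all the plateaus at level $\ell$ together weigh little more than the ball around one of them.

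\begin{lemma}\label{lem:few}
Fix $\ell\ge F-\delta$ and $0<\iota\le b^2/6$. Then for $N$ large,
\[
\bbE\big[\one_\Omega\,Z(P_{\ell,\iota})\big]\le e^{(\ell+36\iota/b^2)N}.
\]
\end{lemma}

\begin{proof}
Let $\eps=6\iota/b^2\le1$. Given a matrix $\widehat\bG$ and $\bx\in\bSig_N$, put
\[
\bG_\bx=\widehat\bG-\frac{\sqrt2\,\eps}{\beta\sqrt N}\,\bx\bx^\top.
\]
Write $\widehat H,\widehat Z$ and $H_\bx,Z_\bx$ for the Hamiltonians and partition functions of these two matrices. Then
\begin{equation}\label{eq:spike}
\beta\widehat H(\bsig)=\beta H_\bx(\bsig)+\eps NR(\bx,\bsig)^2.
\end{equation}
Let $V=V(\widehat\bG)$ be the set of $\bx$ such that $\bG_\bx\in\Omega$ and $\bx\in P_{\ell,\iota}(\bG_\bx)$. We claim that for $N$ large and every $\widehat\bG$,
\begin{equation}\label{eq:preimages}
\widehat Z(V)\le\frac2a\,e^{(\ell+3\iota+2\eps)N}.
\end{equation}

By \eqref{eq:spike}, each $\by\in V$ satisfies
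\begin{equation}\label{eq:three}
\begin{gathered}
\widehat Z(B_b(\by))\ge e^{(\ell-\iota+\eps b^2)N},\qquad
\widehat Z(B_a(\by))\le e^{(\ell+\iota+\eps)N},\\
\widehat Z(S_a(\by))\le e^{(\ell+\iota+\eps a^2+o(1))N}.
\end{gathered}
\end{equation}
We may assume $V$ is nonempty. Fix one $\bx\in V$ and let $D=B_a(\bx)\cup B_a(-\bx)$, so that $\widehat Z(D)\le2e^{(\ell+\iota+\eps)N}$. For any $\by\in V$, apply \eqref{eq:notrap} for the matrix $\bG_\bx$ to the ball $B_a(\by)$. Since $Z_\bx\le\widehat Z$ and $\ell\ge F-\delta$, we get
\[
\widehat Z(B_b(\by)\setminus D)\le e^{\eps a^2N}Z_\bx(B_a(\by))\le e^{(\ell+\iota+2\eps a^2+o(1))N}.
\]
This is exponentially smaller than $\widehat Z(B_b(\by))$, because $\eps(b^2-2a^2)\ge\eps b^2/2=3\iota$. Hence $\widehat Z(B_b(\by)\cap D)\ge e^{(\ell-\iota)N}$ for all $\by\in V$. Summing over $\by$,
\[
\sum_{\btau\in D}e^{\beta\widehat H(\btau)}\widehat Z(V\cap B_b(\btau))
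=\sum_{\by\in V}e^{\beta\widehat H(\by)}\widehat Z(B_b(\by)\cap D)
\ge e^{(\ell-\iota)N}\widehat Z(V).
\]
So for some $\btau\in D$, the set $V'=V\cap B_b(\btau)$ has $\widehat Z(V')\ge\frac12e^{-(2\iota+\eps)N}\widehat Z(V)$.

Draw $\by,\by'$ independently from $V'$ with probabilities proportional to $e^{\beta\widehat H}$. Their common mean has inner product at least $bN$ with $\btau$, so by Cauchy--Schwarz the mean of $R(\by,\by')$ is at least $b^2=2a$. Therefore $R(\by,\by')\ge a$ with probability at least $a$, and some $\by\in V'$ has $\widehat Z(B_a(\by))\ge a\widehat Z(V')$. Together with \eqref{eq:three}, this proves \eqref{eq:preimages}.

Now expand $\bbE[\one_\Omega Z(P_{\ell,\iota})]$ as a sum over $\bx$, and substitute $\bG=\bG_\bx$ in the term indexed by $\bx$. When $\bG_\bx\in\Omega$, the ratio of the Gaussian densities at $\bG_\bx$ and $\widehat\bG$ is
\[
\exp\left(\frac{2\eps}\beta H_\bx(\bx)+\frac{\eps^2N}{\beta^2}\right)\le e^{3\eps N}.
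\]
Since $H_\bx\le\widehat H$, we obtain $\bbE[\one_\Omega Z(P_{\ell,\iota})]\le e^{3\eps N}\,\bbE\widehat Z(V)$, where $\widehat\bG$ is standard Gaussian. The lemma follows from \eqref{eq:preimages} and $3\iota+5\eps<6\eps$.
\end{proof}

We turn to constructing plateaus. First we check that Proposition~\ref{prop:replicas} applies.

\begin{lemma}\label{lem:flat}
Let $s\in(0,b)$, and let $s_N$ be the unique possible overlap in $[s,s+2/N)$. Then $F^{(2)}_N(1,s_N)\ge2F-o(1)$.
\end{lemma}

\begin{proof}
By Gaussian integration by parts, the $\beta$-derivative of $\frac1N\bbE\log Z(\bSig_N)$ is $\frac\beta2(1-\bbE\int R^2\,\de\mu_\beta^{\otimes2})$. By convexity it converges to $F'(\beta)$, so $\bbE\int R^2\,\de\mu_\beta^{\otimes2}\to8b^2$. Hence for large $N$ we have $\mu_\beta^{\otimes2}(|R|\ge b)\ge b^2$ with probability at least $b^2$. When this holds and $\bG\in\Omega$, symmetry and \eqref{eq:notrap} give
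\[
\frac{b^2}2\le\sum_\bx\mu_\beta(\bx)\,\mu_\beta(B_s(\bx))
\le e^{2\omega_NN}\big(\mu_\beta^{\otimes2}(R=s_N)+e^{-\delta N}\big).
\]
Thus the sum defining $F^{(2)}_N(1,s_N)$ is at least $e^{(2F-o(1))N}$ with probability bounded away from zero. Concentration finishes the proof.
\end{proof}

Take $\rho,c_0$ from Proposition~\ref{prop:replicas} and set $\kappa=c_0^2\rho b^2/(2000\beta^3)$. Then choose $\eta>0$ sufficiently small depending on $(\beta,\delta,\rho,c_0,\kappa)$, and put
\[
\lambda=\frac{\beta\eta^2}\rho,\qquad v=\frac{c_0\eta}{4\beta},\qquad\iota=3\lambda\kappa.
\]
The value of $\kappa$ was chosen so that, whatever $\eta$ is,
\begin{equation}\label{eq:budget}
36\iota/b^2<v^2.
\end{equation}
Define a random probability measure on pairs by
\[
\pi_\phi(\btau,\bsig)=\frac1{\cZ_\phi}\exp\Big(\beta H_\phi(\btau)+\beta H(\bsig)-\lambda N|R(\btau,\bsig)-2\rho|\Big).
\]
Let $\la\cdot\ra_\phi$ denote the average over independent samples from $\pi_\phi$, and let $f_N(\phi)=\frac1N\bbE\log\cZ_\phi$. For a sample $(\btau,\bsig)$ we write
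\[
s=R(\btau,\bsig),\qquad L=\frac1N\log Z(S_s(\btau)).
\]
Given the disorder, $\btau$ and $s$, the conditional law of $\bsig$ is
\begin{equation}\label{eq:conditional}
\pi_\phi(\bsig\mid\btau,s)=e^{\beta H(\bsig)-LN}\,\one\{\bsig\in S_s(\btau)\}.
\end{equation}
Probabilities below refer to the joint law of the disorder and the sample.

\begin{lemma}\label{lem:angle}
After passing to a further subsequence, there is $\phi\in(0,\eta)$ such that
\begin{equation}\label{eq:lower}
f_N(\phi)\ge2F-\beta\eta^2/2-o(1),
\end{equation}
and such that with probability $1-o(1)$ a sample from $\pi_\phi$ satisfies
\[
H^\perp(\bsig)\ge vN,\qquad\rho\le s\le3\rho,\qquad L\ge F-\beta\eta^2.
\]
\end{lemma}

\begin{proof}
The pair $(H_\phi,H_{-t})$ has the same law as $(H_{\phi+t},H)$. Hence
\begin{equation}\label{eq:rotate}
f_N(\phi+t)-f_N(\phi)=\frac1N\bbE\log\Big\la e^{-\beta\sin(t)H^\perp(\bsig)-\beta(1-\cos t)H(\bsig)}\Big\ra_\phi.
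\end{equation}
In particular the $f_N$ are uniformly Lipschitz. Lemma~\ref{lem:flat} at overlap $2\rho$ gives $f_N(0)\to2F$, so we may assume that $f_N\to f$ uniformly on $[0,1]$, with $f$ Lipschitz. Since $H^\perp$ is independent of $\pi_0$, Jensen's inequality in \eqref{eq:rotate} gives $f_N(t)\ge f_N(0)-\beta t^2/2$. This proves \eqref{eq:lower} for every $\phi\in(0,\eta)$.

Next split $\cZ_\eta$ according to the overlap. For overlaps in $[\rho,3\rho]$ use \eqref{eq:chaos}. For the others use the trivial bound $F^{(2)}_N\le2F+o(1)$ and the penalty, which is at least $\lambda\rho=\beta\eta^2$. We get
\[
f(\eta)\le2F-\min\{c_0(1-\cos\eta),\beta\eta^2\}\le f(0)-c_0\eta^2/3.
\]
So there is $\phi\in(0,\eta)$ at which $f$ is differentiable and $f'(\phi)\le-c_0\eta/3<-\beta v$. Fix $t>0$ small enough that
\[
f(\phi+t)-f(\phi)<-\beta vt-\beta t^2/2.
\]
The average inside the logarithm in \eqref{eq:rotate} is a ratio of two partition functions, so it equals $e^{(f(\phi+t)-f(\phi)+o(1))N}$ with probability $1-o(1)$. When $\max|H|\le N$, it is also at least
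\[
\pi_\phi\big(H^\perp(\bsig)<vN\big)\,e^{-(\beta vt+\beta t^2/2)N}.
\]
Hence $\pi_\phi(H^\perp(\bsig)<vN)\to0$ in probability.

Finally, with probability $1-o(1)$ the partition functions of $H$ and $H_\phi$ are both $e^{(F+o(1))N}$. Then the pairs with $s\notin[\rho,3\rho]$ contribute at most $e^{(2F-\beta\eta^2+o(1))N}$ to $\cZ_\phi$. The same bound holds for the pairs with $L<F-\beta\eta^2$, since there are only $N+1$ spheres around each $\btau$. Both contributions are negligible by \eqref{eq:lower}.
\end{proof}

Fix this $\phi$. We now show that $\bsig$ is a plateau at level $L$ with probability bounded below.

\begin{lemma}\label{lem:many}
A sample from $\pi_\phi$ satisfies
\begin{align}
Z(B_a(\bsig))&\le e^{(L+\lambda\kappa+o(1))N}
&&\text{with probability }1-o(1),\label{eq:outer}\\
Z(B_b(\bsig))&\ge(b^2/2)\,e^{LN}
&&\text{with probability at least }b^2,\text{ for }N\text{ large}.\label{eq:inner}
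\end{align}
\end{lemma}

\begin{proof}
For \eqref{eq:outer} we may assume that $\bG\in\Omega$ and that the conclusions of Lemma~\ref{lem:angle} hold. In particular $s-\kappa>0$ and $L\ge F-\delta$. We have
\[
S_a(\bsig)\subseteq A\cup B_{s-\kappa}(\btau)\cup B_{s-\kappa}(-\btau),
\qquad A=\{\bsig'\in S_a(\bsig):|R(\btau,\bsig')|<s-\kappa\}.
\]
With probability $1-o(1)$ we have $\max|H_\phi-H|\le2\eta N$. So by \eqref{eq:locking} and \eqref{eq:lower}, with probability $1-o(1)$,
\[
\big\la\one\{s\le3\rho\}\,Z(A)\big\ra_\phi
\le\frac{e^{(3F-c_0\kappa^2+2\beta\eta+o(1))N}}{e^{(2F-\beta\eta^2/2-o(1))N}}
\le e^{(F-2\beta\eta)N}.
\]
Here we took $\eta$ small enough that $5\beta\eta\le c_0\kappa^2$. By Markov's inequality, $Z(A)\le e^{(F-\beta\eta)N}\le e^{LN}$ with probability $1-o(1)$.

Since $s$ takes at most $N+1$ values, its sampled value has $\pi_\phi(s\mid\btau)\ge N^{-2}$ with probability $1-o(1)$. Comparing with the conditional probability of the sphere $S_{s-\kappa}(\btau)$, which is at most $1$, gives
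\[
Z(S_{s-\kappa}(\btau))\le N^2e^{(L+\lambda\kappa)N}.
\]
By \eqref{eq:notrap}, $Z(B_{s-\kappa}(\pm\btau))\le e^{(L+\lambda\kappa+o(1))N}$. A bound of the same form therefore holds for $Z(S_a(\bsig))$, and a second use of \eqref{eq:notrap} gives \eqref{eq:outer}.

For \eqref{eq:inner} we estimate the energy of $\bsig$ in two ways. Raise the coefficient of $H(\bsig)$ in $\cZ_\phi$ from $\beta$ to $\beta+\eta$. Bounding the resulting free energy below by Jensen's inequality, and above by dropping the penalty, we find
\[
f_N(\phi)+\frac\eta N\bbE\la H(\bsig)\ra_\phi\le F(\beta)+F(\beta+\eta)+o(1).
\]
By \eqref{eq:ab} and \eqref{eq:lower}, for $\eta$ small and $N$ large this implies $\frac1N\bbE\la H(\bsig)\ra_\phi\le\frac\beta2(1-6b^2)$. On the other hand, with $(\btau',\bsig')$ a second sample, Gaussian integration by parts gives
\[
\frac1N\bbE\la H(\bsig)\ra_\phi
=\frac\beta2\,\bbE\Big\la1+\cos(\phi)R(\bsig,\btau)^2-R(\bsig,\bsig')^2-\cos(\phi)R(\bsig,\btau')^2\Big\ra_\phi.
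\]
Let $K=\la\bsig\bsig^\top\ra_\phi/N$ and $K'=\la\btau\btau^\top\ra_\phi/N$. These matrices have the same law, because $(H,H_\phi)$ is exchangeable. Hence, in the Frobenius norm,
\[
\bbE\la R(\bsig,\btau')^2\ra_\phi=\bbE\operatorname{tr}(KK')\le\bbE\|K\|^2=\bbE\la R(\bsig,\bsig')^2\ra_\phi.
\]
Comparing the two estimates of the energy, we conclude that $\bbE\|K\|^2\ge3b^2$.

Now let $\bsig''$ be a second draw from \eqref{eq:conditional}, with the same $\btau$ and $s$. Then $\bbE R(\bsig,\bsig'')^2$ is the expected squared norm of the conditional mean of $\bsig\bsig^\top/N$ given the disorder, $\btau$ and $s$. By Jensen's inequality it is at least $\bbE\|K\|^2\ge3b^2$. So $\bbP[|R(\bsig,\bsig'')|\ge b]\ge2b^2$. With probability at least $b^2$, the conditional probability of this event given the disorder and $(\btau,\bsig)$ is therefore at least $b^2$. By \eqref{eq:conditional} that conditional probability is at most $2Z(B_b(\bsig))e^{-LN}$, which proves \eqref{eq:inner}.
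\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:traps}]
Suppose \eqref{eq:goal} fails. Consider the set of levels
\[
\mathcal L=\{F-\beta\eta^2+k\lambda\kappa:k=0,1,\dots,\lceil\rho/\kappa\rceil\},
\]
which does not depend on $N$. On $\Omega$ we have $L\le F+\omega_N$, so with probability $1-o(1)$ some $\ell\in\mathcal L$ has $\ell\le L\le\ell+\lambda\kappa$. By Lemmas~\ref{lem:angle} and~\ref{lem:many}, with probability at least $b^2-o(1)$ there is $\ell\in\mathcal L$ such that
\[
\bG\in\Omega,\qquad L\ge\ell,\qquad\bsig\in P_{\ell,\iota},\qquad H^\perp(\bsig)\ge vN.
\]
Bounding the probability of this event by means of \eqref{eq:conditional}, we get
\[
b^2-o(1)\le\sum_{\ell\in\mathcal L}\bbE\Big[\one_\Omega\sum_{\bx\in P_{\ell,\iota}}e^{\beta H(\bx)-\ell N}\,\one\{H^\perp(\bx)\ge vN\}\Big].
\]
For fixed $\bx$, the event $H^\perp(\bx)\ge vN$ is independent of $\bG$ and has probability at most $e^{-v^2N}$. By Lemma~\ref{lem:few}, the right side is at most $|\mathcal L|\,e^{(36\iota/b^2-v^2)N}$. This tends to zero by \eqref{eq:budget}, a contradiction.

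Thus \eqref{eq:goal} holds. By concentration there is $c>0$ with $\bbP[T_N\ge c]\ge1-e^{-cN}$ for all large $N$. When $T_N\ge c$, a ball attaining the maximum in $T_N$ is a $(c,\delta)$-trap.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta=1$. For $r>0$ the balls $B_r(\bx)$ and $B_r(-\bx)$ are disjoint, so each has Gibbs mass at most $1/2$. The dynamics can leave $B_r(\bx)$ only from $S_r(\bx)$. The bottleneck ratio bound \cite[Theorem 7.4]{LP17} therefore gives $\tmix(\beta)\ge e^{NT_N}/4$.

As a function of $\beta$, $T_N$ is Lipschitz with constant $2\max|H|/N$. So $\liminf_N\bbE T_N$ is continuous in $\beta$, and by \eqref{eq:goal} it is bounded away from zero on compact subsets of $(1,\infty)$. By concentration, the theorem holds with a single $c$ for $\beta_*\le\beta\le\max(\beta_*,\beta_0)$. Larger $\beta$ are covered by \cite[Theorem 1.1]{Sel25}, which is used only to make $c$ uniform as $\beta\to\infty$.
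\end{proof}

\begin{remark}
As in \cite{Sel25}, Gaussianity can be dropped. Let the entries of $\bG$ be IID with mean $0$, variance $1$ and bounded third absolute moment. Replace the maximum and minimum in $NT_N$ by their log-sum-exp versions with parameter $J$, where $r$ runs over the positive overlap values. This changes $T_N$ by $O(1/J)$. The smoothed version of $NT_N$ has third derivative $O_J(N^{-3/2})$ in each entry of $\bG$, so the Lindeberg principle \cite{Cha05} shows that its mean is within $O_J(\sqrt N)$ of the Gaussian value. Thus \eqref{eq:goal} persists. Also $\operatorname{Var}T_N=O(1/N)$ by the Efron--Stein inequality. Hence for each $\beta>1$ and $\delta>0$ there is $c>0$ such that, with probability $1-o(1)$, a $(c,\delta)$-trap exists and $\tmix(\beta)\ge e^{cN}$.
\end{remark}

\section{Proof of Proposition~\ref{prop:replicas}}\label{sec:replicas}

Let $\zeta$ be the distribution function of a probability measure on $[0,1]$. The Parisi PDE and functional are
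\[
\partial_t\Phi+\frac{\beta^2}2\big(\Phi_{xx}+\zeta(t)\Phi_x^2\big)=0,\quad\Phi(1,x)=\log(2\cosh x),
\qquad
\cP(\zeta)=\Phi(0,0)-\frac{\beta^2}2\int_0^1t\zeta(t)\,\de t.
\]
For a standard Brownian motion $W$, let $X_0=0$ and $\de X_t=\beta^2\zeta(t)\Phi_x(t,X_t)\,\de t+\beta\,\de W_t$. Set
\[
M_t=\Phi_x(t,X_t),\qquad U_t=\Phi_{xx}(t,X_t),\qquad\Gamma(t)=\bbE M_t^2,\qquad\chi(t)=\bbE U_t.
\]

\begin{proposition}[\cite{Gue03,Tal06a,AC15,JT16,JT17}]\label{prop:parisi}
For every $\zeta$, the function $\Phi(t,\cdot)$ is even, $|\Phi_x|\le1$, and $0<\Phi_{xx}\le1$. For $k\ge1$, the derivative $\partial_x^k\Phi$ is continuous and is bounded uniformly in $\zeta$. These derivatives and $\Phi$ converge uniformly when $\zeta$ converges in $L^1$. Moreover
\begin{equation}\label{eq:ito}
\de M_t=\beta U_t\,\de W_t,\qquad
\de U_t=-\beta^2\zeta(t)U_t^2\,\de t+\beta\Phi_{xxx}(t,X_t)\,\de W_t.
\end{equation}
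Finally $F=\min_\zeta\cP(\zeta)$, and for the minimizer $\Gamma(q)=q$ on the support of $\de\zeta$.
\end{proposition}

In particular $\cP$, $\Gamma$ and $\chi$ depend continuously on $\zeta$. We will prove each free energy bound for step functions $\zeta$ and then let them increase to the minimizer.

A \emph{cascade} is a finite list of vectors $\bv_1,\dots,\bv_k\in\bbR^n$ with weights $0\le m_1\le\dots\le m_k\le1$. Let $z_1,\dots,z_k$ be independent standard Gaussians, and put
\[
\bh=\beta\sum_{j\le k}z_j\bv_j,\qquad C_j=\sum_{i\le j}\bv_i\bv_i^\top.
\]
For a function $f(z_1,\dots,z_k)$ of at most linear growth, let $f_k=f$ and $f_{j-1}=m_j^{-1}\log\bbE_{z_j}e^{m_jf_j}$, read as $\bbE_{z_j}f_j$ if $m_j=0$. Write $\cE[f]=f_0$, which is monotone in $f$. Let $\bbE^f$ denote expectation under the tilted law with density $\prod_je^{m_j(f_j-f_{j-1})}$. Then
\begin{equation}\label{eq:perturb}
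\cE[f+g]\le\cE[f]+\log\bbE^fe^g.
\end{equation}
Indeed, let $\Delta_j=(f+g)_j-f_j$. Then $e^{\Delta_{j-1}}$ is the conditional $L^{m_j}$ mean of $e^{\Delta_j}$ under the tilted law, which is at most its conditional expectation.

Let $H^1,\dots,H^n$ be jointly Gaussian copies of $H$ with $\bbE H^i(\bsig)H^l(\btau)=w_{il}NR(\bsig,\btau)^2/2$, where all $w_{il}>0$. Write $\|A\|_w^2=\sum_{i,l}A_{il}^2/w_{il}$, and let $\circ$ denote the entrywise product. We use the following form of the Guerra--Talagrand bound. The case $w_{il}\equiv1$ is stated in this way in \cite[Section 2]{OAI26c}.

\begin{proposition}[cf.\ \cite{Gue03,Tal07,Che13,Pan18}]\label{prop:guerra}
For any cascade and any symmetric $n\times n$ matrices $Q$ and $\Lambda$,
\begin{multline*}
\frac1N\bbE\log\sum_{(R(\bsig^i,\bsig^l))_{i,l}=Q}e^{\beta\sum_iH^i(\bsig^i)}
\le\cE\Big[\log\sum_{\bu\in\{\pm1\}^n}e^{\la\bh,\bu\ra+\la\bu,\Lambda\bu\ra}\Big]-\operatorname{tr}(\Lambda Q)\\
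-\Theta+\frac{\beta^2}4\|w\circ Q-C_k\|_w^2,
\qquad\text{where}\quad
\Theta=\frac{\beta^2}4\sum_{j=1}^km_j\big(\|C_j\|_w^2-\|C_{j-1}\|_w^2\big).
\end{multline*}
\end{proposition}

\begin{proof}
By continuity assume $0=m_0<m_1<\dots<m_k<m_{k+1}=1$. Take a Ruelle probability cascade with these parameters (see \cite{Pan13}), carrying an independent copy of the field $\bh$ for each site. On the constrained configurations, interpolate with coefficient $\sqrt t$ on $\beta\sum_iH^i$ and $\sqrt{1-t}$ on the fields. Given two samples, let $\widetilde R$ be their matrix of cross-overlaps and $\mathsf j$ the number of levels they share. Under the averaged Gibbs measure, $\mathsf j=j$ with probability $m_{j+1}-m_j$ for every $t$. By integration by parts, the $t$-derivative of the free energy is
\[
\frac{\beta^2}4\Big(\|w\circ Q-C_k\|_w^2-\|C_k\|_w^2+\bbE\big\la\|C_{\mathsf j}\|_w^2-\|w\circ\widetilde R-C_{\mathsf j}\|_w^2\big\ra\Big)
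\le\frac{\beta^2}4\|w\circ Q-C_k\|_w^2-\Theta.
\]
At $t=0$, add $N\sum_{i,l}\Lambda_{il}(R(\bsig^i,\bsig^l)-Q_{il})=0$ to the exponent and drop the constraint. The sites decouple and give the first two terms of the bound.
\end{proof}

Our cascades come from trees. Suppose $n$ replicas travel together from time $0$ and split into smaller groups at prescribed times in $[0,1]$. Given a step function $\zeta$, partition $[0,1]$ into intervals on which $\zeta$ and the groups are constant. For each interval $I$ and each group $A$ present during $I$, include the vector $\sqrt{|I|}\,\one_A$ with weight $\zeta|_I/|A|$. Sort these by weight, breaking ties by time. Weights are nondecreasing along the path of each replica, so each replica receives its increments in chronological order. We call this the \emph{tree cascade}. For $f=\sum_i\log(2\cosh h_i)$ and $w_{il}\equiv1$, it satisfies
\begin{equation}\label{eq:tree}
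\cE[f]=n\Phi(0,0),\qquad\Theta=\frac{n\beta^2}2\int_0^1t\zeta(t)\,\de t.
\end{equation}
To see this, consider the increment of group $A$ on $I=[t,t']$. By the Cole--Hopf formula, integrating it out turns $|A|\Phi(t',\cdot)$ into $|A|\Phi(t,\cdot)$ and leaves the other replicas unchanged. The same increment raises $\|C_j\|^2$ by $|A|^2(t'^2-t^2)$. Its tilted law is the transition kernel of $X$ from $t$ to $t'$, by Girsanov's theorem. So under $\bbE^f$ the partial sums of the fields are copies of $X$, which agree until they split and are conditionally independent afterwards.

\begin{lemma}\label{lem:zeta}
Under the hypothesis of Proposition~\ref{prop:replicas}, the minimizer $\zeta$ satisfies
\[
\lim_{t\downarrow0}\zeta(t)=0,\qquad\zeta(t)>0\text{ for }t>0,\qquad
\chi(0)=\frac1\beta,\qquad\chi(t)=\int_t^1\zeta\ \text{ for }t\in[0,b].
\]
\end{lemma}

\begin{proof}
Use the tree cascade for two replicas splitting at $s$, with $\la\bu,\Lambda\bu\ra=\nu u_1u_2$. Under the tilted law for $\nu=0$, with spins drawn independently given the fields, $u_1u_2$ has mean $\Gamma(s)$. Thus \eqref{eq:perturb}, \eqref{eq:tree} and Hoeffding's lemma give
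\[
F^{(2)}_N(1,s)\le2\cP(\zeta)+\nu(\Gamma(s)-s)+\nu^2/2.
\]
Passing to the minimizer and optimizing $\nu$ gives $F^{(2)}_N(1,s)\le2F-(\Gamma(s)-s)^2/2$. Since $\Gamma$ is continuous, the hypothesis forces $\Gamma(t)=t$ on $[0,b]$.

By \eqref{eq:ito}, $\beta^2\bbE U_t^2=\Gamma'(t)=1$ on $[0,b]$. At $t=0$ this gives $\chi(0)=1/\beta$. Differentiating again,
\[
\zeta(t)=\frac{\bbE\,\Phi_{xxx}(t,X_t)^2}{2\,\bbE U_t^3}
\]
for almost every $t\in[0,b)$, and hence for all such $t$ by right-continuity. The right side is continuous, and it vanishes at $t=0$ because $\Phi(0,\cdot)$ is even. It is positive for $t>0$, because $X_t$ has full support and the bounded, strictly increasing function $\Phi_x(t,\cdot)$ is not affine.

Finally, $\chi(1)=1-\Gamma(1)$, and $\chi'=-\zeta\Gamma'$ almost everywhere by \eqref{eq:ito}. Integration by parts yields
\[
\chi(t)=\int_t^1\zeta-\zeta(t)\big(\Gamma(t)-t\big)-\int_{(t,1]}\big(\Gamma(q)-q\big)\,\de\zeta(q).
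\]
The last term vanishes by Proposition~\ref{prop:parisi}, and the middle term vanishes for $t\le b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:replicas}]
We begin with \eqref{eq:locking}, for which $w_{il}\equiv1$. By Lemma~\ref{lem:zeta}, the minimizer satisfies
\begin{equation}\label{eq:alpha}
\alpha:=1-\beta^2\chi(0)\chi(a)=\beta\int_0^a\zeta\in(0,1].
\end{equation}
We will choose $\theta\in(0,a)$ small, and then $\rho\le\theta/6$ small depending on $\theta$. Label $\btau,\bsig,\bsig'$ by $0,1,2$, and write
\[
s=q+d,\qquad s'=q-d,\qquad\text{so that}\quad0\le q,d\le3\rho\le\theta/2.
\]
Take $\la\bu,\Lambda\bu\ra=\nu u_0(u_1-u_2)$ with $\nu=\alpha d/2$. Then $\operatorname{tr}(\Lambda Q)=2\nu d$.

For now let $\zeta$ be any step function. Implicit constants depend only on $\beta$, and also on $\theta$ where indicated. Start from the tree cascade in which replica $0$ splits off at time $q$ and replicas $1,2$ split at time $a$, with $\theta$ among the partition points. Let
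\[
\be=(1,0,0),\qquad\be_-=(0,1,-1),\qquad\gamma=\frac d{\theta-q}\le\frac{2d}\theta.
\]
For the intervals $I\subseteq[q,\theta]$, replace the vector $\sqrt{|I|}\,\be$ by $\sqrt{|I|}\,(\be+\gamma\be_-)$, keeping its weight and position. We apply Proposition~\ref{prop:guerra} to this modified cascade. Note that all increments before time $a$ precede all increments after time $a$.

\smallskip
\emph{The covariance terms.} If $C_j$ are the covariances of the tree cascade, the modified ones are
\[
\widetilde C_j=C_j+p_j(\be\be_-^\top+\be_-\be^\top)+\gamma p_j\,\be_-\be_-^\top,
\]
where $p_j$ increases from $0$ to $d$ along the modified increments. Since $\la\be,C_j\be_-\ra=0$,
\[
\|\widetilde C_j\|^2=\|C_j\|^2+4(1+\gamma^2)p_j^2+2\gamma p_j\la\be_-,C_j\be_-\ra.
\]
The middle term is nondecreasing in $j$. The factor $\la\be_-,C_j\be_-\ra$ vanishes before time $a$. After time $a$ we have $p_j=d$, and this factor grows by $|I|$ with each increment of replica $1$ or $2$. Hence the modified cascade has
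\begin{equation}\label{eq:theta}
\Theta\ge\frac{3\beta^2}2\int_0^1t\zeta(t)\,\de t+\beta^2\gamma d\int_a^1\zeta.
\end{equation}
The matrices $\widetilde C_k$ and $Q$ agree in row and column $0$, and
\begin{equation}\label{eq:mismatch}
\frac{\beta^2}4\|Q-\widetilde C_k\|^2=\frac{\beta^2}2\big((\gamma d)^2+(r-a+\gamma d)^2\big)\le\beta^2(r-a)^2+O_\theta(d^4).
\end{equation}

\smallskip
\emph{The field term.} First integrate out the increments after time $a$, given fields $(x_0,x_1,x_2)$ at time $a$. By \eqref{eq:perturb} and Hoeffding's lemma, the result is at most
\[
\sum_{i=0}^2\Phi(a,x_i)+\nu\,\Phi_x(a,x_0)\big(\Phi_x(a,x_1)-\Phi_x(a,x_2)\big)+2\nu^2.
\]
Let $X^0$ and $X^1$ be the partial sums of the unmodified fields of replicas $0$ and $1$. Then
\[
(x_0,x_1,x_2)=(X^0_a,\ X^1_a+y,\ X^1_a-y),\qquad y=\gamma(X^0_\theta-X^0_q).
\]
Write the preceding bound as $f+g+2\nu^2$, where $f=\Phi(a,X^0_a)+2\Phi(a,X^1_a)$. Let $M^i$, $U^i$ denote $\Phi_x$, $\Phi_{xx}$ evaluated along $X^i$. Taylor's theorem gives
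\[
|g|\le y^2+2\nu|y|,\qquad g=U^1_a\big(y^2+2\nu yM^0_a\big)+O(y^4+\nu|y|^3).
\]
We apply \eqref{eq:perturb} to the increments before time $a$, for which $\cE[f]=3\Phi(0,0)$. Under $\bbE^f$, the processes $X^0,X^1$ are copies of $X$ that split at time $q$. In particular
\[
y=\gamma\beta(W_\theta-W_q)+\gamma\beta^2\int_q^\theta\zeta(t)M^0_t\,\de t,
\]
where $W$ drives $X^0$. So $y$ is a Gaussian of variance $O_\theta(d^2)$ plus a term bounded by $O(d)$. For $d$ small depending on $\theta$, the inequality $e^g\le1+g+g^2e^{|g|}$ therefore gives
\[
\log\bbE^fe^g\le\bbE^f\big[U^1_a(y^2+2\nu yM^0_a)\big]+O_\theta(d^4).
\]
Let $\bbE_q$ denote conditional expectation under $\bbE^f$ given the common path up to time $q$. For $t\ge q$, \eqref{eq:ito} gives $\bbE_q[(W_\theta-W_q)M^0_t]=\beta\int_q^{t\wedge\theta}\bbE_qU^0_{t'}\,\de t'$, which lies in $[0,\beta\theta]$. Consequently
\[
\bbE_q[y^2]=\beta^2\gamma d+O(\zeta(\theta)d^2),\qquad
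\bbE_q[yM^0_a]=\beta^2\gamma\int_q^\theta\bbE_qU^0_t\,\de t+O(\zeta(\theta)d).
\]
Also by \eqref{eq:ito}, $\bbE^f|U^0_t-\chi(0)|=O(\sqrt\theta)$ for $t\le\theta$. The variable $U^1_a\in(0,1]$ has mean $\chi(a)$, and it is independent of $X^0$ given the path up to time $q$. Hence
\begin{equation}\label{eq:field}
\log\bbE^fe^g\le\beta^2\gamma d\,\chi(a)+2\nu d\,\beta^2\chi(0)\chi(a)+O\big((\sqrt\theta+\zeta(\theta))d^2\big)+O_\theta(d^4).
\end{equation}

\smallskip
\emph{Conclusion.} Combining \eqref{eq:theta}, \eqref{eq:mismatch} and \eqref{eq:field},
\begin{multline*}
F^{(3)}_N(s,s',r)\le3\cP(\zeta)+\beta^2\gamma d\Big(\chi(a)-\int_a^1\zeta\Big)-2\nu d\big(1-\beta^2\chi(0)\chi(a)\big)+2\nu^2\\
+\beta^2(r-a)^2+O\big((\sqrt\theta+\zeta(\theta))d^2\big)+O_\theta(d^4).
\end{multline*}
The constants are uniform in $\zeta$, so we may pass to the minimizer. The second term then vanishes by Lemma~\ref{lem:zeta}, and the next two sum to $-\alpha^2d^2/2$ by \eqref{eq:alpha}. Since $\zeta(\theta)\to0$ as $\theta\downarrow0$, we can choose $\theta$ and then $\rho$ so that each of the two $O(\cdot)$ terms is at most $\alpha^2d^2/8$. As $d=(s-s')/2$, this proves \eqref{eq:locking} for any $c_0\le\alpha^2/16$.

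It remains to prove \eqref{eq:chaos}. Use the tree cascade for two replicas splitting at $s$, with $\Lambda=0$ and $w_{12}=w$. The field term is $2\Phi(0,0)$. Before time $s$ we have $\|C_j\|_w^2=2(1+1/w)t^2$ at time $t$, so $\Theta$ exceeds its value in \eqref{eq:tree} by $\frac{\beta^2}2(\frac1w-1)\int_0^st\zeta(t)\,\de t$. Also $\|w\circ Q-C_k\|_w^2=2(1-w)^2s^2/w$. Passing to the minimizer,
\[
F^{(2)}_N(w,s)\le2F-\frac{\beta^2(1-w)}{2w}\left(\int_0^st\zeta(t)\,\de t-(1-w)s^2\right).
\]
This gives \eqref{eq:chaos} for any $c_0\le\frac14\int_0^\rho t\zeta(t)\,\de t$, and the integral is positive by Lemma~\ref{lem:zeta}.
\end{proof}

\end{document}
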